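\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{Defi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exas}[equation]{Examples}
\numberwithin{equation}{subsection}

\def\AAA{\mathbb A}\def\CC{\mathbb C}\def\GG{\mathbb G}
\def\OO{\mathbb O}\def\PP{\mathbb P}\def\VV{\mathbb V}
\def\Bc{\mathcal B}\def\Cc{\mathcal C}\def\Dc{\mathcal D}\def\Ec{\mathcal E}
\def\Fc{\mathcal F}\def\Gc{\mathcal G}\def\Hc{\mathcal H}\def\Ic{\mathcal I}
\def\Mc{\mathcal M}\def\Nc{\mathcal N}\def\Oc{\mathcal O}\def\Tc{\mathcal T}
\def\Uc{\mathcal U}\def\Xc{\mathcal X}\def\Yc{\mathcal Y}
\def\gen{\mathfrak g}\def\eps{\varepsilon}\def\del{\partial}
\def\on{\operatorname}\def\ol{\overline}\def\wt{\widetilde}
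\def\lra{\longrightarrow}
\def\Bun{\mathbf{Bun}}\def\ad{\on{ad}}\def\res{\on{res}}\def\Th{\on{Th}}
\def\Hom{\on{Hom}}\def\Ext{\on{Ext}}\def\Spec{\on{Spec}}
\def\prf{\noindent{\sl Proof: }}

\title{Higher currents and theta functions\\ for $G$-bundles on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We extend to algebraic surfaces the description of non-abelian theta functions by conformal blocks. Let $X$ be a smooth projective surface, $G$ a simple simply connected group, $L$ a very ample line bundle on $X$, and $\mu$ the corresponding Donaldson line bundle on the moduli stack of $G$-bundles. We show that the level one conformal blocks of the smooth curves in $|L|$ extend canonically to a coherent sheaf $\VV$ on $|L|$, and that for large instanton number $d$ the space of sections of $\mu$ is dual to $H^0(|L|,\VV(d))$. This holds on the components of the moduli stack obtained by gluing in small instantons and, for $G=SL_r$, on the whole Gieseker moduli stack. We deduce an asymptotic Verlinde formula for all $X$ and $G$. The proof identifies the first order effect of a small instanton with a degree one element of the higher current algebra of Faonte, Hennion and Kapranov, and derives from this a Ward identity and a finiteness theorem.
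\end{abstract}

\tableofcontents
\addtocounter{section}{-1}

\section{Introduction}

\paragraph{(0.1)} Let $G$ be a simple, simply connected complex group, $\gen$ its Lie algebra, and $C$ a smooth projective curve. The Picard group of the moduli stack $\Bun_G(C)$ has a positive generator $\Theta$. Sections of its powers are the non-abelian theta functions. The action of the affine Kac-Moody algebra on bundles trivialized near a point leads to a complete description of them. The dual of $H^0(\Bun_G(C),\Theta^k)$ is the space of conformal blocks (coinvariants) of level $k$ \cite{BL,Fa1,KNR}, and its dimension is given by the Verlinde formula \cite{TUY,Fa1}.

Faonte, Hennion and Kapranov \cite{FHK} showed that the starting point of this theory survives in every dimension. They constructed a dg-Lie algebra $\gen^\bullet_n$ of higher currents acting on the derived moduli space of rigidified bundles, and central extensions acting on determinant line bundles. They expected this symmetry to yield geometric information about the moduli spaces. Here we obtain, in dimension $2$, the counterpart of the main classical application: a description of the theta functions.

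\paragraph{(0.2)} Let $X$ be a smooth projective surface and $L$ a very ample line bundle on $X$. Restricting bundles to a curve $C\in|L|$ and pulling back $\Theta$, one gets the {\em Donaldson line bundle} $\mu$ on $\Bun_G(X)$. Its sections were proposed by Losev, Moore, Nekrasov and Shatashvili \cite{LMNS} as the conformal blocks of a four-dimensional WZW theory, with $L$ playing the role of the level.

These spaces have been studied mainly for $G=SL_r$. Le Potier's strange duality conjecture relates them to moduli of one-dimensional sheaves. It has been proved in a number of cases on rational and K3 surfaces, see, e.g., \cite{Da,Abe,GY,Yu,MO}. The Euler characteristics of $\mu$ are the K-theoretic Donaldson invariants, studied in \cite{GNY,Go,GK}. The closest precursor of our result is in the work of G\"ottsche \cite{Go}. For rank $2$ on rational surfaces, he conjectured that their generating series has a pole of order $\chi(L)$ with leading coefficient $2^g$, where $g$ is the genus of $C$ \cite[Conj.~1.7]{Go}. Assuming strange duality, he explained this by a sheaf of rank $2^g$ on $|L|$. We know of no earlier description of the sections of $\mu$ on a general surface, or for a general group.

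\paragraph{(0.3)} Gluing a small instanton into a bundle raises its instanton number $d$ by $1$. Starting from any component of the stack of suitably unobstructed bundles and repeating this operation, we get a sequence of irreducible smooth open substacks $\Mc^d\subset\Bun_G(X)$. We call it a {\em tower} (Definition \ref{def:tower}). Towers exist for all $X$ and $G$. Our main result is the following (Theorem \ref{thm:main}).

\vskip .2cm
\noindent{\bf Theorem.} {\em There is a canonical coherent sheaf $\VV$ on $|L|$ whose fiber at any curve $C$, possibly singular or non-reduced, is $H^0(\Bun_G(C),\Theta)^*$. For every tower and all $d\gg0$, restriction of bundles to curves induces an isomorphism}
\[
H^0(\Mc^d,\mu)^*\;\simeq\;H^0\bigl(|L|,\VV(d)\bigr).
\]

Over the smooth curves, $\VV$ is the bundle of level one conformal blocks. Higher levels are accounted for by multiple curves. The theorem also holds for the irreducible component $\ol{\Mc^d}$ of $\Bun_G(X)$. For $G=SL_r$ it holds for the stack of all Gieseker semistable sheaves with trivial determinant and $c_2=d$ (Corollary \ref{cor:gieseker}).

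Let $N_g(G)$ be the level one Verlinde number in genus $g$. For simply laced $G$ it equals $|Z(G)|^g$. The theorem implies that $\dim H^0(\Mc^d,\mu)$ is eventually a polynomial in $d$, and gives the {\em asymptotic Verlinde formula}
\[
\dim H^0(\Mc^d,\mu)\;=\;N_g(G)\,\frac{d^n}{n!}+O(d^{n-1}),\qquad n=\dim|L|.
\]
So the pattern predicted by G\"ottsche holds, for spaces of sections, on every surface and for every group.

\paragraph{(0.4)} The higher currents enter as follows. The first cohomology of $\gen_2^\bullet$ contains the classes $\xi\otimes\Omega$, where $\xi\in\gen$ and $\Omega=[1/z_1z_2]$ is the Martinelli-Bochner class. In \cite[\S5.3]{FHK} such classes appear as deformations of the moduli space. If $\xi$ is a long root vector, the cocycle $\exp(\xi/z_1z_2)$ defines a bundle which extends over the puncture, with one more unit of instanton number. Thus these currents lead from $\Mc^d$ to $\Mc^{d+1}$.

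We expand a theta function on $\Mc^{d+1}$ in powers of $\xi$. The constant term gives a {\em boundary value map}
\[
\del: H^0(\Mc^{d+1},\mu)\lra H^0(\Mc^d,\mu)\otimes H^0(X,L).
\]
It makes $\bigoplus_dH^0(\Mc^d,\mu)^*$ a module over the homogeneous coordinate ring of $|L|$. The linear term must be regular as the insertion point runs over $X$. This forces a differential equation on $\del f$, the {\em Ward identity}. Regularity of the higher terms implies that the module is finitely generated. Finally, the Ward identity shows that an eigenvector of $\del$ with eigenvalue $s\in H^0(X,L)$ depends only on the restriction of the bundle to the curve $\{s=0\}$. This identifies the sheaf associated to the module.

\paragraph{(0.5)} Several tools are borrowed. Stabilization by small instantons is due to Taubes \cite{Ta}. Our algebraic version uses bundles on surfaces with planes attached, as in \cite{Bu,MTT}. The relation between instantons and nilpotent orbits goes back to \cite{Kr}. The twisting of \S\ref{ss:twist} is a form of the Serre construction. Induction on $c_2$ through the boundary is familiar for vector bundles \cite{GL,OG}. Since the stacks $\Mc^d$ are smooth, no derived geometry is needed.

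We treat only $H^0$, and we give no effective bound on $d$. For $G\neq SL_r$ we neither use nor prove that all towers eventually coincide. The theorem holds for each of them.

\paragraph{(0.6)} Chapter \ref{sec:theta} introduces $\Theta$, $\mu$ and the differential operator of the Ward identity. Chapter \ref{sec:inst} develops the gluing of small instantons. In Chapter \ref{sec:bdry} we construct $\del$ and study leading terms of theta functions along the boundary. Chapter \ref{sec:ward} proves the Ward identity and finite generation. In Chapter \ref{sec:main} we study the fibers of restriction to a curve and prove the main theorem.

\section{Theta functions on curves and surfaces}\label{sec:theta}

We work over $\CC$. Let $X$ be a smooth connected projective surface with canonical bundle $K$. We assume only that $L$ is nontrivial and globally generated, and that the general member of $|L|$ is connected. Put $W=H^0(X,L)$, so $\dim W\geq2$. Let $P=|L|$ be the space of lines in $W$ and $\Cc\subset X\times P$ the universal curve. We write $C_s$ for the curve defined by $s\in W-\{0\}$.

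The dual Coxeter number of $G$ is denoted $h^\vee$. For a $G$-bundle $E$ and a representation $R$, the associated vector bundle is $R(E)$. We identify $\ad E=\gen(E)$ with its dual. All moduli stacks of torsors below are algebraic by \cite{HR}.

\subsection{Bundles on curves}

\begin{prop}\label{prop:sc}
For any projective curve $C$, possibly non-reduced, the stack $\Bun_G(C)$ is smooth, connected and simply connected.
\end{prop}

For connectedness, see also \cite{BF}.

\vskip .2cm
\prf Smoothness follows from the vanishing of $H^2$ on $C$. If $C$ is smooth, the stack has the homotopy type of $\on{Map}(C,BG)$ \cite{AB,Te}, and $BG$ is $3$-connected.

Let $C$ be reduced, with normalization $\wt C$ and conductor subschemes $D\subset C$, $\wt D\subset\wt C$. Then $\Bun_G(C)\to\Bun_G(\wt C)$ is a fiber bundle with fiber $G(\wt D)/G(D)$. Both groups are extensions of powers of $G$ by unipotent groups, so the fiber is connected and simply connected.

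Finally, for a square zero thickening $C\subset C'$, the morphism $\Bun_G(C')\to\Bun_G(C)$ is, locally on the base, the quotient stack of one vector bundle by another. So it is a homotopy equivalence. \qed

\vskip .2cm
Let $\Yc=\Bun_G(\Cc/P)$ be the stack of pairs $(C,Q)$ with $C\in|L|$ and $Q$ a $G$-bundle on $C$. It is smooth over $P$ with irreducible fibers. For $S\to P$ we write $\Yc_S=\Yc\times_PS$. Consider the line bundle
\[
\Dc=\det R\Gamma(C,\ad Q)^{-1}\otimes\det R\Gamma(C,\gen\otimes\Oc_C).
\]
Over the open set $P^\circ$ of smooth curves, the relative Picard group of $\Yc$ is infinite cyclic. It has a generator $\Theta$, trivialized along the section given by the trivial bundle, with $\Theta^{2h^\vee}\simeq\Dc$ \cite{KNR,Fa2}. For $C\in P^\circ$ of genus $g$ we have
\[
\dim H^0(\Bun_G(C),\Theta)=N_g(G)\geq1
\]
by the results recalled in (0.1).

Since $\Yc$ is smooth, $\Theta$ extends to every quasi-compact open substack containing that section. Since the fibers over $P$ are irreducible, two extensions differ by a divisor pulled back from $P$. Hence there is a unique extension to $\Yc$ for which the trivialization along the section extends. We denote it again by $\Theta$. By the same uniqueness, $\Theta^{2h^\vee}\simeq\Dc$ on $\Yc$.

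\subsection{Bundles on the surface}\label{ss:surface}

\paragraph{A. The Donaldson line bundle.} The {\em instanton number} $d$ of a $G$-bundle $E$ on $X$ is defined by $c_2(\ad E)=2h^\vee d$. Consider the restriction morphism
\[
\res:\Bun_G(X)\times P\lra\Yc .
\]
The ideal of $\Cc$ is $L^{-1}\boxtimes\Oc(-1)$. Therefore the degree of $\res^*\Dc$ on $\{E\}\times P$ is
\[
\chi(\gen\otimes L^{-1})-\chi(\ad E\otimes L^{-1})=c_2(\ad E).
\]
So, over the bundles of instanton number $d$, we can write
\begin{equation}\label{eq:mu}
\res^*\Theta=\mu\boxtimes\Oc(d).
\end{equation}
This defines $\mu$. Each $s\in W-\{0\}$ identifies $\mu$ with the pullback of $\Theta$ under $\res_s:\Bun_G(X)\to\Bun_G(C_s)$.

\paragraph{B. The operator $\nabla$.} We call $E$ {\em regular} if
\[
H^0(X,\ad E)=0,\qquad H^0(X,\ad E\otimes K\otimes L)=0.
\]
The second condition means that $H^2(\ad E\otimes L^{-1})=0$, and it implies $H^2(\ad E)=0$. Regular bundles form a smooth Deligne-Mumford open substack $\Uc\subset\Bun_G(X)$, and $\res:\Uc\times P\to\Yc$ is smooth. The spaces $H^1(\ad E\otimes K\otimes L)$ form a vector bundle $\Hc$ on $\Uc$.

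A section $s\neq0$ identifies $L^{-1}$ with $\Oc(-C_s)$, and hence $\Hc$ with the relative cotangent bundle of $\res_s$. Being a pullback, $\mu=\res_s^*\Theta$ has a canonical connection along the fibers,
\[
\nabla_s:\mu\lra\mu\otimes\Hc .
\]
It depends regularly on $s\in W-\{0\}$ and is homogeneous of degree $1$ in $s$. So it is linear in $s$. We obtain a first order differential operator
\[
\nabla:\mu\otimes W\lra\mu\otimes\Hc,\qquad\nabla(f\otimes s)=\nabla_sf.
\]
Its symbol at $E$ is the multiplication map
\begin{equation}\label{eq:mult}
H^1(\ad E\otimes K)\otimes W\lra H^1(\ad E\otimes K\otimes L).
\end{equation}

\section{Small instantons}\label{sec:inst}

\subsection{The standard instanton}

\paragraph{A. Twisting along root lines.} Let $\OO\subset\gen$ be the orbit of a long root vector. Its closure $\ol\OO=\OO\cup\{0\}$ is a normal cone of dimension $2h^\vee-2\geq2$ \cite{VP,Wa}. We write $A_k$ for the space of homogeneous functions of degree $k$ on $\ol\OO$, so $A_1=\gen^*$. Every $\xi\in\OO$ is the image of the raising operator under a homomorphism $SL_2\to G$. As an $SL_2$-module,
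\begin{equation}\label{eq:sl2}
\gen\simeq S^2(\CC^2)\oplus(\CC^2)^{\oplus(2h^\vee-4)}\oplus(\text{a trivial module}).
\end{equation}

Let $E$ be a $G$-bundle on a scheme $Y$ without embedded points. A {\em root line} in $E$ is a morphism $\xi:\Lambda\to\ad E$ from a line bundle which, on a dense open subscheme, sends local generators into $\OO(E)$. Exponentiation gives a homomorphism $\Lambda\to\underline{\on{Aut}}(E)$. So any $\Lambda$-torsor $e$ on an open subset of $Y$ defines a {\em twisted bundle} $E_e$ on that subset. The bundle $E_e$ inherits the root line $\xi$, and $(E_e)_{-e}=E$. For any representation $R$, the kernels of $\xi$ on $R(E)$ and on $R(E_e)$ are canonically the same.

\paragraph{B. The local model.} Let $V$ be a $2$-dimensional vector space. Let $\PP=\PP(V\oplus\CC)$ be its projective closure, with coordinates $[z_1:z_2:u]$ and line at infinity $\ell=\{u=0\}$. For $b\in V$ and $\xi\in\OO$, let $I_{b,\xi}$ be the twist of the trivial bundle on $\PP-\{b\}$ with transition function
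\begin{equation}\label{eq:model}
\exp\Bigl(\frac{u^2\,\xi}{(z_1-b_1u)(z_2-b_2u)}\Bigr).
\end{equation}
It is {\em framed}, that is, trivialized on $\ell$. For $G=SL_2$ it extends over $b$ as the nonsplit extension
\[
0\to\Oc\to F\to\Ic_b\to0,
\]
which is locally free. In general it is induced from $F$, so it also extends to $\PP$. The extensions form an algebraic family, because $V\times\OO$ is homogeneous under $V\times G$.

The scalar cocycle in \eqref{eq:model} spans the socle of $H^1(\PP-\{b\},\Oc(-\ell))=H^2_{\{b\}}(\Oc)$. Hence the construction is independent of coordinates if we regard $\xi$ as an element of $\OO\otimes\det V$.

\begin{prop}\label{prop:model}
Let $I=I_{b,\xi}$.

(a) For any representation $R$, the space $H^0(\PP,R(I)(j))$ is zero for $j<0$ and is annihilated by $\xi^{j+1}$ for $j\geq0$.

(b) We have $c_2(\ad I)=2h^\vee$. Also, $H^1(\ad I(j))=0$ for $j\geq1$ and $H^2(\ad I(j))=0$ for $j\geq-2$.

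(c) The framing extends uniquely to the double line $2\ell$. The obstruction to extending it to $3\ell$ is $\xi\in\gen\otimes H^1(\ell,\Oc(-2))$.

(d) The map $(b,\xi)\mapsto I_{b,\xi}$ is an open embedding of $V\times\OO$ into the stack of framed bundles on $\PP$.
\end{prop}

\prf The bundle $R(I)$ is a sum of symmetric powers of $F$. The bundle $S^pF$ is filtered by the subsheaves $S^iF$, $0\leq i\leq p$, with quotients $\Ic_b^i$, and $\xi^{i+1}$ annihilates $S^iF$. Now $H^0(\Ic_b^i(j))=0$ for $i>j$, while $H^1(\Ic_b^i(j))=0$ for $i\leq j+1$. Together with \eqref{eq:sl2} and Serre duality, this gives (a) and (b).

Part (c) follows from \eqref{eq:model} and the vanishing of $H^\bullet(\ell,\Oc(-1))$.

By (a), the framed bundle $I$ has no automorphisms. Its deformation complex $R\Gamma(\ad I(-1))$ has cohomology only in degree $1$, of dimension $2h^\vee=\dim(V\times\OO)$. So for (d) it suffices to check injectivity on points. We recover $\xi$ from (c). We recover $b$ because $I$ is nontrivial exactly on the lines through $b$. \qed

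\subsection{Gluing}\label{ss:glue}

\paragraph{A. Surfaces with bubbles.} Let $X^{(m)}$ be the variety of $m$-tuples of distinct points of $X$. Let $\Xc_m$ be the blowup of $X\times X^{(m)}\times\AAA^m$ along the $m$ disjoint subvarieties $\{y=x_i,\ u_i=0\}$, where $y$ denotes the point of the first factor. It is flat and projective over $X^{(m)}\times\AAA^m$.

Consider a point of the base, and put $J=\{i:u_i=0\}$. The fiber over this point consists of the blowup $\wt X$ of $X$ at the $x_i$, $i\in J$, and the planes $\PP_i=\PP(T_{x_i}X\oplus\CC)$. These planes, the {\em bubbles}, are attached along the exceptional curves $\ell_i$. Let $E$ be a $G$-bundle on $X$, and choose
\[
b_i\in T_{x_i}X,\qquad\xi_i\in\OO(E)_{x_i}\otimes K_{x_i}^{-1},\qquad i\in J.
\]
Gluing the pullback of $E$ to the framed bundles $I_{b_i,\xi_i}$ gives a $G$-bundle on the fiber. We denote it $E\#_JI$.

\begin{prop}\label{prop:glue}
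The bundles $E\#_JI$ with $E$ regular form an open substack $\Bc_m$ of the stack of $G$-bundles on the fibers of $\Xc_m$. It is Deligne-Mumford and smooth over $X^{(m)}\times\AAA^m$. Forgetting the $i$th bubble makes the divisor $\{u_i=0\}$ a fiber bundle, with fiber $\AAA^2\times\OO$, over the part of $\Bc_{m-1}\times X$ where all the points are distinct.
\end{prop}

\prf Pullback along the blowup $\pi$ of a smooth point of a surface is an open embedding of stacks of bundles, since $R\pi_*\Oc=\Oc$. So, by Proposition \ref{prop:model}(d), the bundles obtained by attaching some $I_{b,\xi}$ at $x_i$ form an open substack of $\{u_i=0\}$, fibered as stated. Removing the complements of these substacks, for all $i$, we see that the bundles $E\#_JI$ with arbitrary $E$ form an open substack.

For $\Ec=E\#_JI$ there is an exact sequence
\[
0\to\bigoplus_{i\in J}\ad I_{b_i,\xi_i}(-1)\lra\ad\Ec\lra\ad E|_{\wt X}\to0 .
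\]
The first term has no $H^0$ or $H^2$. So if $E$ is regular, then
\[
H^0(\ad\Ec)=H^2(\ad\Ec)=H^2(\ad\Ec\otimes L^{-1})=0.
\]
This gives smoothness and finiteness of automorphism groups.

The locus where $E$ is regular is open in each stratum. It remains to see that it is stable under generization. Forgetting the bubbles which persist in a given generization, we may assume that it has none. It is then regular by semicontinuity. \qed

\paragraph{B. Towers.} Let $\Mc$ be a connected component of $\Uc$. The bundles $E\#I$ with $E\in\Mc$ form a connected substack of $\Bc_1$, so they lie in one connected component of $\Bc_1$. The part $u\neq0$ of this component is $\Mc^+\times X\times\GG_m$, for a connected component $\Mc^+$ of $\Uc$. Comparing Euler characteristics of adjoint bundles, we see that the instanton number of $\Mc^+$ exceeds that of $\Mc$ by $1$.

\begin{Defi}\label{def:tower}
A {\em tower} is a sequence $(\Mc^d)_{d\geq d_0}$ of connected components of $\Uc$ such that $\Mc^d$ has instanton number $d$ and $\Mc^{d+1}=(\Mc^d)^+$.
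\end{Defi}

Given a tower, let $\Bc^d_m\subset\Bc_m$ consist of the bundles $E\#_JI$ with $E\in\Mc^{d+m-|J|}$. It is a union of connected strata for the normal crossing divisor $u_1\cdots u_m=0$. By the definition of $\Mc^+$, with each stratum it contains the adjacent strata of one dimension more. So $\Bc^d_m$ is open. It is irreducible, with dense open part $\Mc^{d+m}\times X^{(m)}\times\GG_m^m$.

\subsection{Explicit gluing}\label{ss:twist}

Fix a very ample divisor $H$ on $X$, used to measure degrees.

\begin{lem}\label{lem:points}
Let $F$ be a vector bundle on $X$ and $c$ an integer. Every dense open subset of $X$ contains a finite set on which no nonzero morphism $B\to F$, with $B$ a line bundle of degree $\geq c$, can vanish.
\end{lem}

\prf Take $N$ general curves $D_j\in|H|$. The degrees of line subsheaves of $F|_{D_j}$ are bounded above. So a morphism $B\to F$ vanishing at sufficiently many points of each $D_j$ vanishes on all the $D_j$, and factors through $B(NH)$. For large $N$ it must be zero. \qed

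\begin{prop}\label{prop:twist}
Let $E$ be a $G$-bundle on $X$ with a root line $\xi:\Lambda\to\ad E$. Let $C\in|L|$ and $e_C\in H^1(C,\Lambda|_C)$. Fix a representation $R$ and an integer $c$. There exist a finite set $Z\subset X-C$ and a class $e\in H^1(X-Z,\Lambda)$ restricting to $e_C$, with the following properties.

(a) The family $E_{u^2e}$ on $(X-Z)\times\AAA^1$ extends to a bundle on the blowup of $X\times\AAA^1$ along $Z\times\{0\}$, whose fiber at $u=0$ has the form $E\#_ZI$. In particular, $E_{te}$ extends to $X$ for every $t\neq0$.

(b) For $t\neq0$, every morphism $\phi:B\to R(E_{te})$ from a line bundle of degree $\geq c$ is annihilated by $\xi$. Hence it comes from a morphism $B\to R(E)$.
\end{prop}

\prf Apply Lemma \ref{lem:points} to $\bigoplus_{i=1}^{\dim R}R(E)\otimes\Lambda^{-i}$ and $c$, in the open subset of $X-C$ where $\xi$ takes values in $\OO(E)$. Enlarge the resulting set $Z$ so that no nonzero section of $\Lambda^{-1}\otimes K(C)$ vanishes at all but one of its points.

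By Serre duality $\Ext^2(\Ic_Z,\Lambda(-C))=0$, so $e_C$ lifts to $\Ext^1(\Ic_Z,\Lambda)$. By the Cayley-Bacharach criterion \cite[Th.~5.1.1]{HL}, some class in $\Ext^1(\Ic_Z,\Lambda(-C))$ is nonzero in the local $\Ext^1$ at every point of $Z$. Adding a general multiple of it, we get a lift $e$ with the same property.

(a) Work \'etale locally near $z\in Z$, with coordinates $z_1,z_2$. We can trivialize $E$ and $\Lambda$ so that $\xi$ is constant and $e=[1/z_1z_2]$. Then $E_{u^2e}$ is the pullback of $I_{0,\xi}$ under the map $[z_1:z_2:u]$. This map is regular on the blowup.

(b) Suppose $\xi\phi\neq0$, and let $i\geq1$ be maximal with $\psi=\xi^i\phi\neq0$. Since $\xi\psi=0$, we can view $\psi$ as a morphism $B\to R(E)\otimes\Lambda^{-i}$ on $X-Z$, and hence on $X$. Near $z\in Z$, the morphism $\phi$ is given by $\phi_1,\phi_2$, regular for $z_1\neq0$ and $z_2\neq0$ respectively, with $\phi_2=\exp(t\xi/z_1z_2)\phi_1$. Therefore
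\[
\xi^{i-1}\phi_2-\xi^{i-1}\phi_1=t\psi/z_1z_2 .
\]
The right side is thus a \v Cech coboundary, which forces $\psi(z)=0$. This contradicts the choice of $Z$. \qed

\begin{cor}\label{cor:twist}
(a) If $E$ is regular, we can choose $e$ so that all the $E_{te}$, $t\neq0$, are regular. If moreover $E\in\Mc^d$, the family $E_{u^2e}$ defines a morphism $\AAA^1\to\Bc^d_m$, where $m=|Z|$.

(b) Regular bundles exist, and so do towers.
\end{cor}

\prf Take $R=\gen$ and $c\leq\min(0,-\deg(K\otimes L))$. For $t\neq0$, sections of $\ad E_{te}$ and of $\ad E_{te}\otimes K\otimes L$ are then sections for $E$ which commute with $\xi$. So if $E$ is regular, the family lies in $\Bc_m$. It meets the open substack $\Bc^d_m$, and its part $u\neq0$ is connected. This proves (a).

If $E$ is generically trivial and not regular, choose $\xi$ not commuting with one of the offending sections. Twisting then lowers the sum of the two dimensions and preserves generic triviality. Starting from the trivial bundle, we get (b). \qed

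\section{Theta functions near the boundary}\label{sec:bdry}

From now on we fix a tower and put $\Th^d=H^0(\Mc^d,\mu)$. In this chapter we write $\Xc=\Xc_1$ and $\Bc=\Bc^d_1$. The divisor $\{u=0\}\subset\Bc$ is denoted $\Bc_0$. It is fibered over $\Mc^d\times X$, with fiber coordinates $(b,\xi)$.

\subsection{The boundary value map}\label{ss:del}

Restriction of bundles to curves is defined on the open substack of $\Bc\times P$ where $u\neq0$ or $x\notin C$. Its complement has codimension $2$. So $\res^*\Theta$ extends uniquely to $\Bc\times P$. The extension has the form $\wt\mu\boxtimes\Oc(d+1)$, where $\wt\mu$ equals $\mu$ for $u\neq0$.

On the part of $\Bc_0\times P$ where $x\notin C$, we also have $\res^*\Theta=\mu\boxtimes\Oc(d)$, with $\mu$ pulled back from $\Mc^d$. There the equation of $\Cc$ trivializes $L\boxtimes\Oc(1)$. Multiplication by this equation gives an isomorphism
\begin{equation}\label{eq:mu0}
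\wt\mu|_{\Bc_0}\simeq\mu\boxtimes L .
\end{equation}
It descends to $\Bc_0$ because the curves missing $x$ form an affine space.

For $f\in\Th^{d+1}$, let $\wt f$ be its pullback to $\Bc-\Bc_0=\Mc^{d+1}\times X\times\GG_m$.

\begin{prop}\label{prop:del}
(a) The section $\wt f$ of $\wt\mu$ extends to $\Bc$. Its restriction to $\Bc_0$ is the pullback of an element $\del f\in\Th^d\otimes W$.

(b) The image of $\del^2:\Th^{d+2}\to\Th^d\otimes W\otimes W$ consists of symmetric tensors.

(c) Let $S$ be an affine scheme, $s:S\to W-\{0\}$ a morphism, and $\Fc$ an $\Oc(S)$-module. Let $\vartheta$ be a section of $\Theta\otimes\Fc$ on an open substack $\Yc'\subset\Yc_S$. If $f\in\Th^{d+1}\otimes\Fc$ equals $\res^*\vartheta$ over $\Yc'$, then $\del f=\res^*\vartheta\cdot s$ over $\Yc'$.
\end{prop}

\prf (a) We may work over $X-C_s$ for some $s\in W$, where $\wt\mu=\res_s^*\Theta$. The group $\GG_m$ acts on $\Xc$ and $\Bc$ by rescaling $u$. It preserves $\res_s$ and $\wt f$. The affine coordinates on the bubble are $z_i/u$, so $\lambda\in\GG_m$ acts on $\Bc_0$ by
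\[
(b,\xi)\longmapsto(\lambda^{-1}b,\lambda^{-2}\xi).
\]
Suppose $f\neq0$, and let $j$ be the order of $\wt f$ along $\Bc_0$. Then $(u^{-j}\wt f)|_{\Bc_0}$ is homogeneous of weight $j$, where $b$ has weight $1$ and $\xi$ has weight $2$. Functions on $\AAA^2\times\OO$ extend to $\AAA^2\times\ol\OO$. So they have nonnegative weights, and those of weight $0$ are constant. This proves (a).

(b) Let $f\in\Th^{d+2}$. View it as a rational section of $\res_s^*\Theta$ on the part of $\Bc^d_2$ where $x_1,x_2\notin C_s$. By (a) it is regular outside $\{u_1=u_2=0\}$, hence everywhere. Set $u_1$ and $u_2$ to zero in the two possible orders. The results are $\del^2f(x_1,x_2)$ and $\del^2f(x_2,x_1)$, both divided by $s(x_1)s(x_2)$.

(c) Consider the open substack of $\Bc\times S$ where $s(x)\neq0$ and $\res$ takes values in $\Yc'$. The sections $\wt f$ and $\res^*\vartheta$ agree there for $u\neq0$. Since $u$ is not a zero divisor on $\Oc_\Bc\otimes\Fc$, they also agree for $u=0$. By \eqref{eq:mu0}, the formula holds where $s(x)\neq0$. It then holds everywhere, because $s$ defines a divisor flat over $S$. \qed

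\vskip .2cm
By (b), the transposes of $\del$ make $\bigoplus_d(\Th^d)^*$ a graded module over $S^\bullet(W^*)$, the homogeneous coordinate ring of $P$.

\subsection{The normal cone and leading terms}

\paragraph{A. The normal cone.} Fix $E\in\Mc^d(\CC)$ and a basis of the line $\mu_E$. Put $T=H^1(X,\ad E)$. For $x\in X$, let $\wt X_x$ be the blowup at $x$, with exceptional curve $\ell$. The spaces
\[
\Tc_x=H^1\bigl(\wt X_x,\ad E(2\ell)\bigr)
\]
form a vector bundle on $X$. Indeed, $\ad E(\ell)$ has the same cohomology as $\ad E$, so restriction to $\ell$ gives an exact sequence
\[
0\to T\otimes\Oc_X\lra\Tc\lra\ad E\otimes K^{-1}\to0 .
\]
Let $\Nc\subset\Tc$ be the preimage of $\ol\OO(E)\otimes K^{-1}$, and $\Nc^\circ$ the preimage of $\OO(E)\otimes K^{-1}$. The variety $\Nc$ is normal and irreducible. The complement $\Nc-\Nc^\circ=T\times X$ has codimension at least $2$.

\begin{rem}
If $E$ is trivialized near $x$, there is an exact sequence
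\[
0\to T\lra H^1(X-\{x\},\ad E)\lra H^1(\gen_x^\bullet)\to0,
\]
where $\gen_x^\bullet$ is the higher current algebra at $x$. It comes from the fibration used in \cite[\S5.3]{FHK} to define the action of $\gen_x^\bullet$. The space $\Tc_x$ is the part lying over $\gen\otimes\Omega$.
\end{rem}

For a line bundle $M$ on $X$, let $\Sigma_k(M)$ be the space of sections of $M$ on $\Nc$ which are homogeneous of degree $k$ along the fibers. Restriction to $T\times X$ gives a map
\[
\rho:\Sigma_k(M)\lra S^k(T^*)\otimes H^0(X,M).
\]
A vector $v\in T$ acts on $\Nc$ by translations. The corresponding derivation $D_v:\Sigma_k(M)\to\Sigma_{k-1}(M)$ commutes with $\rho$.

\begin{lem}\label{lem:linear}
The subspace $\rho(\Sigma_1(M))\subset H^1(\ad E\otimes K)\otimes H^0(M)$ is annihilated by the multiplication map to $H^1(\ad E\otimes K\otimes M)$.
\end{lem}

\prf We have $\Sigma_1(M)=H^0(X,\Tc^*\otimes M)$. Relative Serre duality for the family $\wt X_x$ identifies $\Tc^*$ with the bundle of spaces $H^1(X,\Ic_x\otimes\ad E\otimes K)$. The other cohomology groups of these sheaves vanish. So $\rho$ is the map
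\[
H^1\bigl(X\times X,\Ic_\Delta\otimes((\ad E\otimes K)\boxtimes M)\bigr)\lra H^1\bigl(X\times X,(\ad E\otimes K)\boxtimes M\bigr),
\]
where $\Delta$ is the diagonal. Multiplication is restriction to $\Delta$. \qed

\paragraph{B. Leading terms.} The next statement says that $\Nc$ behaves as the normal cone to $\{E\}\times X$ in a compactification of $\Mc^{d+1}$.

\begin{prop}\label{prop:symbol}
There is a filtration $\Th^{d+1}=F^0\supset F^1\supset\cdots$ with zero intersection, together with injective linear maps
\[
\sigma_k:F^k/F^{k+1}\lra\Sigma_k(L),
\]
having the following property. For $f\in F^k$, the section $\del f$ vanishes at $E$ to order at least $k$, and its Taylor term of degree $k$ is $\rho(\sigma_kf)$.
\end{prop}

\prf \underbar{\sl Step 1: a modification of $\Bc$.} Let $D\subset\Xc$ be twice the divisor swept out by the surfaces $\wt X_x$. Pull back the group scheme $\underline{\on{Aut}}(E)$ to $\Xc$, and let $\Gc$ be its N\'eron blowup along the unit section over $D$. We use the following properties \cite[\S\S3,4]{MRR}.
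\begin{itemize}
\item The group scheme $\Gc$ is smooth and affine, with Lie algebra $\ad E(-D)$. Its restriction to $D$ is the vector group $\ad E(-D)|_D$.
\item After any base change for which $D$ remains a Cartier divisor, $\Gc$-torsors are the same as $G$-bundles identified with $E$ over $D$.
\end{itemize}
Let $\Bc'$ be the stack of $\Gc$-torsors on the fibers of $\Xc$ whose induced $G$-bundle $\Ec$ lies in $\Bc$. The morphism $\Bc'\to\Bc$ is an isomorphism for $u\neq0$.

We compute $\Bc'_0=\{u=0\}$. A torsor on $\wt X_x\cup_\ell\PP$ is a pair of torsors identified over $\ell$. Division by $u^2$ identifies $\Oc(-D)$ with $\Oc(2\ell)$ on $\wt X_x$ and with $\Oc(-2)$ on $\PP$. So torsors on $\wt X_x$ form the vector space $\Tc_x$, and torsors on $\ell$ form the vector space $(\ad E\otimes K^{-1})_x$. Torsors on $\PP$ are bundles trivialized on $2\ell$. By Proposition \ref{prop:model}(c), those we allow are parametrized by the pairs $(b,\xi)$, and restrict on $\ell$ to $\xi$. Therefore
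\[
\Bc'_0=\{(x,b,\nu):\ b\in T_xX,\ \nu\in\Nc^\circ_x\}.
\]
This variety is irreducible. It maps to the part of $\Bc_0$ lying over $E$.

On $\wt X_x\cup\PP$ we have an exact sequence
\begin{equation}\label{eq:neron}
0\to\ad E(\ell)|_{\wt X_x}\lra\ad\Ec(-D)\lra\ad I_{b,\xi}(-2)\to0 .
\end{equation}
Both outer terms have no $H^0$ or $H^2$. So $\Bc'$ is smooth over $X\times\AAA^1$, with relative tangent spaces $H^1(\ad\Ec(-D))$.

\vskip .2cm
\noindent\underbar{\sl Step 2: the leading term.} Let $f\neq0$. On $\Bc'$ write $\wt f=u^jf'$, where $\sigma=f'|_{\Bc'_0}$ is nonzero. By \eqref{eq:mu0}, $\sigma$ is a section of $L$. We claim that it does not depend on $b$.

Let $x(u)$ be a formal arc in $X$ with $x(0)=x$. The pullback of $\Xc$ along $u\mapsto(x(u),u)$ is the blowup of $X\times\Spec\CC[[u]]$ at the point $(x,0)$. This scheme and its group scheme $\Gc$ do not depend on the arc. Only the identification of the exceptional plane with $\PP$ changes, by the translation through $x'(0)$.

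By smoothness, any point $(x,b,\nu)$ extends to a $\Gc$-torsor on this blowup. Varying $x(u)$, we get from this one torsor arcs in $\Bc'$ through all the points $(x,b',\nu)$. They define the same bundle on $X$ over $\CC((u))$, so $\wt f$ takes the same value on all of them. This proves the claim.

Thus $\sigma$ is a section on $\Nc^\circ$, and it extends to $\Nc$. An element $\lambda\in\GG_m$ rescales $\nu$ by $\lambda^{-2}$, and $\wt f$ is invariant. Hence $j=2k$ is even and $\sigma\in\Sigma_k(L)$. We define $F^k$ by the condition that $u^{2k}$ divides $\wt f$ on $\Bc'$, and put $\sigma_kf=(u^{-2k}\wt f)|_{\Bc'_0}$.

\vskip .2cm
\noindent\underbar{\sl Step 3: comparison with $\del f$.} Work \'etale locally near a point of $\Bc_0$ over $E$. Use a trivialization of $\wt\mu$ whose restriction to $\Bc_0$ comes from trivializations of $\mu$ and $L$. Let $v\in T$, and let $\ol\eta$ be a local vector field on $\Mc^d$ with value $v$ at $E$. Choose a vector field $\eta$ on $\Bc$, tangent to the fibers over $X\times\AAA^1$, whose restriction to $\Bc_0$ lifts $\ol\eta$.

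Multiplication by $u^2$ on $\ad\Ec$ factors through $\ad\Ec(-D)$. So $u^2\eta$ lifts to a regular vector field $\eta'$ on $\Bc'$. For $u=0$, the factorization is restriction to $\wt X_x$, followed by the inclusion $\ad E\subset\ad E(\ell)$ and the first arrow of \eqref{eq:neron}. Hence $\eta'|_{\Bc'_0}=D_v$.

For $f\in F^k$ and vectors $v_1,\dots,v_i\in T$, we therefore have on $\Bc'$
\[
\eta_1\cdots\eta_i\,\wt f=u^{2k-2i}\bigl(D_{v_1}\cdots D_{v_i}\sigma_kf+O(u)\bigr).
\]
At $u=0$ the left side is $(\ol\eta_1\cdots\ol\eta_i\,\del f)(E)$. So this derivative vanishes for $i<k$, and equals $D_{v_1}\cdots D_{v_k}\sigma_kf$ for $i=k$. \qed

\section{The Ward identity and finiteness}\label{sec:ward}

\subsection{The Ward identity}

\begin{thm}\label{thm:ward}
For every $f\in\Th^{d+1}$ we have $\nabla(\del f)=0$.
\end{thm}

\prf Choose a basis $(s_i)$ of $W$ such that all the curves $C_{s_i}$ are smooth. Choose a nonzero section $\vartheta_i$ of $\Theta$ on each $\Bun_G(C_{s_i})$, and let $\vartheta_i^d\in\Th^d$ be its pullback. The pullback is nonzero, since $\res_{s_i}$ is smooth. By Proposition \ref{prop:del}(c),
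\[
\del\vartheta_i^{d+1}=\vartheta_i^d\otimes s_i .
\]
Since $\nabla_{s_i}\vartheta_i^d=0$, the theorem holds for $f=\vartheta_i^{d+1}$.

Let $E$ be a point of the dense open substack of $\Mc^d$ where no $\vartheta^d_i$ vanishes. Subtracting from $f$ a linear combination of the $\vartheta_i^{d+1}$, we may assume that $\del f(E)=0$. Since $\rho$ is bijective in degree $0$, Proposition \ref{prop:symbol} gives $f\in F^1$. So the differential of $\del f$ at $E$ lies in $\rho(\Sigma_1(L))$. By Lemma \ref{lem:linear}, it is annihilated by the symbol \eqref{eq:mult} of $\nabla$. Thus $\nabla(\del f)$ vanishes at $E$, and by density it vanishes everywhere. \qed

\subsection{A vanishing theorem}

\begin{thm}\label{thm:vanish}
Let $M$ be a line bundle on $X$. For $d\gg0$, a very general $E\in\Mc^d$ satisfies
\[
H^0(X,A_k(E)\otimes M^k)=0\qquad\text{for all }k\geq1 .
\]
\end{thm}

The point is that the bound on $d$ is independent of $k$. We will show that each small instanton imposes a point of multiplicity at least $k/2$, and then apply the following standard estimate of Seshadri type.

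\begin{lem}\label{lem:seshadri}
Let $Y$ be a smooth connected projective variety of positive dimension, $B$ a line bundle on $Y$, and $\eps>0$. There is a finite set $Z\subset Y$ such that, for every $k\geq1$, no nonzero section of $B^k$ vanishes to order $\geq\eps k$ at all points of $Z$.
\end{lem}

\prf This is clear for curves. In general, take distinct smooth connected hyperplane sections $D_1,\dots,D_N$. By induction choose sets $Z_i\subset D_i$ which work for $B|_{D_i}$ and $\eps/2$. Let $Z=\bigcup Z_i$.

Suppose a nonzero section as in the statement vanishes along $D_i$ to order exactly $j<\eps k/2$. Its leading term is a nonzero section of $B^k(-jD_i)|_{D_i}\subset B^k|_{D_i}$ vanishing to order $\geq\eps k/2$ on $Z_i$, which is impossible. So it vanishes to order $\geq\eps k/2$ along every $D_i$. Then $\deg B\geq N\eps\deg(Y)/2$, which is false for large $N$. \qed

\vskip .2cm
\noindent{\sl Proof of Theorem \ref{thm:vanish}:} Fix $E_0\in\Mc^{d_0}$, and let $Y\to X$ be the projectivization of the cone $\ol\OO(E_0)$. Sections of $A_k(E_0)\otimes M^k$ are sections of $B^k$ on $Y$, where $B=\Oc(1)\otimes M$. Apply Lemma \ref{lem:seshadri} with $\eps=1/2$, and let $m\geq|Z|$.

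We prove the theorem for $d=d_0+m$. By semicontinuity, it suffices to find for each $k$ one point of $\Mc^{d_0+m}$ where the vanishing holds. Fix $k$. The conclusion of the lemma for this $k$ holds for a general $m$-tuple of points $(x_i,[\xi_i])\in Y$. In particular, we may take the $x_i$ distinct.

By smoothness of $\Bc_m^{d_0}$, there is a bundle $\Ec$ on the blowup of $X\times\Spec\CC[[u]]$ at the points $(x_i,0)$, whose special fiber is $E_0$ with the $I_{0,\xi_i}$ attached. Its generic fiber lies in $\Mc^{d_0+m}$. Suppose that $A_k(\Ec)\otimes M^k$ has a nonzero section $\phi$ on the generic fiber. Multiply $\phi$ by a power of $u$ so that it has order $0$ along $\wt X$.

Consider one bubble $\PP$, with data $(x,\xi)$ and $I=I_{0,\xi}$. Local coordinates identify its formal neighborhood with that of the zero section in $\Oc_\PP(-1)$. There $\Ec$ is isomorphic to the pullback of $I$, because $H^1(\ad I(j))=0$ for $j\geq1$. So we can expand
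\[
\phi=\sum_j\psi_j,\qquad\psi_j\in H^0(\PP,A_k(I)(j)).
\]
By Proposition \ref{prop:model}(a), only $j\geq0$ occur, and $\xi^{j+1}\psi_j=0$.

Thus $\phi$ restricts on $\wt X$ to a nonzero section $\phi_0$ of $A_k(E_0)\otimes M^k$. The framing of $I$ trivializes $E_0$ on the formal neighborhood of $x$. In this trivialization, the Taylor term of $\phi_0$ of degree $j$ is $\psi_j|_\ell$. Its coefficients lie in $\on{Ker}(\xi^{j+1})\subset A_k$.

Now use the weights of the $SL_2$ associated to $\xi$. All weights in $\on{Ker}(\xi^{j+1})$ are $\geq-j$. By \eqref{eq:sl2}, a weight basis of $\gen^*$ contains exactly one element not vanishing at $\xi$. It has weight $-2$, and the others have weight $\leq2$. A monomial of degree $k$ with $i$ factors vanishing at $\xi$ therefore has weight $\leq4i-2k$. So elements of $\on{Ker}(\xi^{j+1})$ vanish at $\xi$ to order $\geq(2k-j)/4$.

Since $j+(2k-j)/4\geq k/2$, the section $\phi_0$ vanishes to order $\geq k/2$ at each $(x_i,[\xi_i])$. This contradicts the choice of these points. \qed

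\subsection{Finite generation}

\begin{thm}\label{thm:finite}
For $d\gg0$, the space $\Th^{d+1}$ is finite-dimensional and $\del:\Th^{d+1}\to\Th^d\otimes W$ is injective.
\end{thm}

\prf Choose $E\in\Mc^d$ as in Theorem \ref{thm:vanish}, for $M=K\otimes L$. The elements of $\Sigma_k(L^k)$ annihilated by all the $D_v$ form the space $H^0(A_k(E)\otimes K^k\otimes L^k)$. Since $L$ embeds in $L^k$, we get:
\begin{equation}\label{eq:noinv}
\text{for $k\geq1$, the $D_v$ have no common kernel on $\Sigma_k(L^k)$ or on $\Sigma_k(L)$.}
\end{equation}
By induction on $k$, it follows that $\rho$ is injective on $\Sigma_k(L)$. Proposition \ref{prop:symbol} then shows that $\del$ is injective.

It remains to prove that $\Sigma=\bigoplus_k\Sigma_k(L)$ is finite-dimensional. Via $\rho$, it is a graded subspace of $S^\bullet(T^*)\otimes W$ stable under differentiation. Its graded dual is therefore a quotient of the $S^\bullet(T)$-module $S^\bullet(T)\otimes W^*$. If this quotient is infinite-dimensional, its support contains a point $\alpha\neq0$ of $T^*$. A nonzero functional on its fiber at $\alpha$ is an element $s\in W-\{0\}$ such that $\alpha^k\otimes s\in\rho(\Sigma_k(L))$ for all $k$.

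Write $\alpha^k\otimes s=\rho(\Phi_k)$. Then $\Phi_0=s$ and $D_v\Phi_k=k\,\alpha(v)\Phi_{k-1}$. We claim that
\[
s^{k-1}\Phi_k=\Phi_1^k\quad\text{in }\Sigma_k(L^k),\qquad k\geq1 .
\]
This is trivial for $k=1$. If it holds for $k-1$, then the difference of the two sides is annihilated by every $D_v$, so it is zero by \eqref{eq:noinv}.

Hence $s\cdot(\Phi_1/s)^k$ is regular on $\Nc$ for every $k$. As $\Nc$ is normal, $\Phi_1/s$ is regular. It is then an element of $\Sigma_1(\Oc_X)$ restricting to $\alpha$. Lemma \ref{lem:linear} for $M=\Oc_X$ gives $\alpha=0$, a contradiction. \qed

\section{Comparison with conformal blocks}\label{sec:main}

\subsection{Restriction to a curve}

Fix any $C\in|L|$ and write $\Yc_C=\Bun_G(C)$.

\begin{thm}\label{thm:connected}
For every $d_1\geq d_0$, the images of the smooth morphisms $\res:\Mc^d\to\Yc_C$, $d\geq d_1$, cover $\Yc_C$. For $d\gg0$, the stack $\Mc^d\times_{\Yc_C}\Mc^d$ is irreducible.
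\end{thm}

\paragraph{A. Hecke curves.} Let $Q$ be a $G$-bundle on $C$ with a root line $\Lambda_C\to\ad Q$, and let $e_C\in H^1(C,\Lambda_C)$. We call the family $t\mapsto Q_{te_C}$, $t\in\AAA^1$, a {\em Hecke curve} through $Q$.

The tangent vectors of Hecke curves span $H^1(C,\ad Q)$. Indeed, $Q$ is trivial on a dense open subscheme of $C$ \cite[Th.~1.1]{BF}. A basis of $\gen$ contained in $\OO$ gives, after clearing denominators, root lines such that $\bigoplus\Lambda_i\to\ad Q$ is generically an isomorphism. Such a map is surjective on $H^1$.

\begin{lem}\label{lem:lift}
Let $E\in\Mc^d$ and $Q=E|_C$. For any Hecke curve through $Q$, the family $Q_{u^2e_C}$ lifts to a morphism $\AAA^1\to\Bc^d_m$ for some $m$, such that the points $x_i$ lie outside $C$ and the value at $u=0$ is $E$ with $m$ bubbles attached.
\end{lem}

\prf Let $\Oc_\eta$ be the semilocal Dedekind ring of $X$ at the generic points of $C$. Every $G$-torsor over the function field of a complex surface is trivial \cite{dJHS}. So $E$ has a generic Borel reduction. This reduction extends over $\Oc_\eta$ by properness, and hence $E$ is trivial over $\Oc_\eta$.

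A generic generator of $\Lambda_C$ defines a point of $\OO$ with values in the Artinian quotient $\Oc_{C,\eta}$. Since $\OO$ is homogeneous and rational, this point factors through an open subset of $\OO$ isomorphic to an open subset of an affine space. So it lifts to $\OO(\Oc_\eta)$.

Clearing denominators, we get a root line $\Lambda\to\ad E$ whose restriction to $C$ factors through a generic isomorphism $\Lambda|_C\to\Lambda_C$. The class $e_C$ lifts to $H^1(C,\Lambda|_C)$. Now apply Proposition \ref{prop:twist} and Corollary \ref{cor:twist}(a). \qed

\paragraph{B. Proof of Theorem \ref{thm:connected}.} Let $\Pi^d$ be the normalization of $\Yc_C$ in $\Mc^d$. It is normal, irreducible and finite over $\Yc_C$. Its degree is the number of components of the geometric generic fiber of $\res$. We will use the following consequence of finiteness: if a morphism from a smooth stack to $\Yc_C$ lifts to $\Pi^d$ on a dense open substack, the lift extends uniquely.

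In particular, the part of $\Bc^d_1$ where $x\notin C$ maps to $\Pi^{d+1}$. On the divisor $u=0$, this map is constant along the connected fibers of the projection to $\Mc^d$. We get a morphism $\Mc^d\to\Pi^{d+1}$, and hence a finite surjection $\Pi^d\to\Pi^{d+1}$ over $\Yc_C$. The degrees cannot decrease forever. So, after increasing $d_1$, all the $\Pi^d$ with $d\geq d_1$ are identified with one stack $\Pi$.

For $d\geq d_1$, the part of $\Bc^d_m$ where all $x_i\notin C$ also maps to $\Pi$. This map sends $E\#_JI$ to the image of $E$. For $|J|\leq1$ this holds by construction. Hence on the divisor $\{u_i=0\}$ the map factors through forgetting the $i$th bubble, and the general case follows by induction on $m$.

Let $\Pi^\circ\subset\Pi$ be the union of the images of the $\Mc^d$, $d\geq d_1$. Since $\res$ is smooth, it has local sections through every point, locally on an atlas of $\Yc_C$. Since $\Pi$ is normal, the image in $\Pi$ of such a section is open. So $\Pi^\circ$ is open, and it is \'etale and separated over $\Yc_C$. Let $n(Q)$ be the number of points in its fiber over $Q$. This function is lower semicontinuous.

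Consider a Hecke curve through $Q$. By Lemma \ref{lem:lift}, the morphism $u\mapsto Q_{u^2e_C}$ lifts to $\Pi^\circ$, starting from any point over $Q$. Lifts starting from distinct points are disjoint. So $n(Q_{e_C})\geq n(Q)$. Since twisting is reversible, $n$ is constant along Hecke curves.

Suppose the reduced closed substack where $n$ is not maximal is nonempty. It contains all Hecke curves through its points. So at a smooth point its tangent space is all of $H^1(C,\ad Q)$, and it must be the whole irreducible stack $\Yc_C$. This is absurd, and therefore $n$ is constant.

A separated \'etale morphism whose fibers have constant finite cardinality is finite. By Proposition \ref{prop:sc}, we get $\Pi^\circ=\Pi=\Yc_C$. This proves the first assertion, and shows that the geometric generic fiber of $\res$ is irreducible for $d\geq d_1$. The second assertion follows, since the projection $\Mc^d\times_{\Yc_C}\Mc^d\to\Mc^d$ is then smooth with irreducible generic fiber. \qed

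\subsection{Eigenvectors of the boundary value map}

Let $S$ be an affine scheme of finite type, $s:S\to W-\{0\}$ a morphism, and $\Fc$ a finitely generated $\Oc(S)$-module. Let $\on{Eig}(s,\Fc)$ be the space of sequences
\[
f_d\in\Th^d\otimes\Fc,\quad d\geq d_0,\qquad\text{such that}\quad\del f_{d+1}=f_d\cdot s .
\]

\begin{prop}\label{prop:eigen}
Pullback under $\res$ defines an isomorphism
\[
H^0(\Yc_S,\Theta\otimes\Fc)\lra\on{Eig}(s,\Fc).
\]
\end{prop}

\prf The map is well defined by Proposition \ref{prop:del}(c). By Theorem \ref{thm:connected}, the stacks $\Mc^d\times S$ form a smooth cover of $\Yc_S$. So the map is injective, and we must show that every $(f_d)\in\on{Eig}(s,\Fc)$ satisfies the descent condition for this cover.

That condition is the vanishing of certain sections of coherent sheaves. By Krull's theorem, it can be checked modulo powers of the maximal ideals of $\Oc(S)$. So we may assume that $S$ is local Artinian, with closed point corresponding to a curve $C$.

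By Theorem \ref{thm:ward},
\[
\nabla_sf_d=\nabla(f_d\cdot s)=\nabla(\del f_{d+1})=0 .
\]
Thus $f_d$ is horizontal along the fibers of $\Mc^d\times S\to\Yc_S$. Consider the difference of its two pullbacks to
\[
(\Mc^d\times S)\times_{\Yc_S}(\Mc^d\times S).
\]
It vanishes on the diagonal and is horizontal along the first projection. Hence it vanishes on the formal neighborhood of the diagonal. For $d\gg0$, this stack is smooth over $S$ with irreducible special fiber, by Theorem \ref{thm:connected}. The pullback of $\Theta\otimes\Fc$ is an iterated extension of line bundles on that fiber. So the difference is zero.

Thus, for $d\gg0$, the section $f_d$ descends to a section $\vartheta_d$ on the open image $\Yc^d\subset\Yc_S$ of $\Mc^d\times S$. By Proposition \ref{prop:del}(c) and descending induction, $f_{d'}=\res^*\vartheta_d$ over $\Yc^d$ for all $d'\leq d$. So the $\vartheta_d$ agree on overlaps. The $\Yc^d$ cover $\Yc_S$, and the glued section pulls back to the given sequence. \qed

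\subsection{The main theorem and its consequences}

\paragraph{A. The duality.}

\begin{thm}\label{thm:main}
(a) There exist a coherent sheaf $\VV$ on $P$ and a section $\theta\in H^0(\Yc,\Theta\otimes\VV)$ with the following universal property. For every $P$-scheme $S$ of finite type and every coherent sheaf $\Fc$ on $S$, evaluation on $\theta$ is an isomorphism
\[
\Hom_S(\VV_S,\Fc)\lra H^0(\Yc_S,\Theta\otimes\Fc).
\]
In particular, $H^0(\Bun_G(C),\Theta)$ is finite-dimensional for every $C\in|L|$, and its dual is the fiber of $\VV$ at $C$.

(b) For every tower and all $d\gg0$, the element
\[
\res^*\theta\in H^0(\Mc^d,\mu)\otimes H^0(P,\VV(d))
\]
defines an isomorphism $H^0(\Mc^d,\mu)^*\to H^0(P,\VV(d))$.
\end{thm}

\prf Take a tower, which exists by Corollary \ref{cor:twist}. By Theorem \ref{thm:finite}, after increasing $d_0$, the graded $S^\bullet(W^*)$-module
\[
\mathbf M=\bigoplus_{d\geq d_0}(\Th^d)^*
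\]
is generated by its finite-dimensional component of degree $d_0$. Let $\VV$ be the associated coherent sheaf on $P$.

Let $S$ be affine and $s:S\to W-\{0\}$ a morphism. Then $\VV_S=\mathbf M\otimes_{S^\bullet(W^*)}\Oc(S)$. By the definition of the module structure and Proposition \ref{prop:eigen},
\[
\Hom_S(\VV_S,\Fc)=\Hom_{S^\bullet(W^*)}(\mathbf M,\Fc)=\on{Eig}(s,\Fc)=H^0(\Yc_S,\Theta\otimes\Fc).
\]
The composite identification is natural in $S$ and $\Fc$. By \eqref{eq:mu}, it is unchanged when $s$ is multiplied by a unit. So these identifications glue, which proves (a). The universal property shows that $(\VV,\theta)$ does not depend on the tower.

By construction, the map defined by $\res^*\theta$ is the canonical map $\mathbf M_d\to H^0(P,\VV(d))$. It is an isomorphism for $d\gg0$ by Serre's theorem. \qed

\vskip .2cm
The section $\res^*\theta$ is defined for all bundles of instanton number $d$. So, for $d\gg0$, every section of $\mu$ on $\Mc^d$ extends to $\Bun_G(X)$. In particular, part (b) also holds for the irreducible component $\ol{\Mc^d}$, taken with its reduced structure.

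\paragraph{B. The asymptotic Verlinde formula.} Let $n=\dim|L|$, and let $g$ be the genus of a smooth member of $|L|$.

\begin{cor}\label{cor:verlinde}
For $d\gg0$, the dimension of $H^0(\Mc^d,\mu)$ is a polynomial in $d$, independent of the tower, with leading term $N_g(G)\,d^n/n!$. The theta functions pulled back from smooth curves of $|L|$ span a subspace of codimension $O(d^{n-1})$.
\end{cor}

\prf The polynomial is the Hilbert polynomial of $\VV$, and $\VV$ is locally free of rank $N_g(G)$ on $P^\circ$. The annihilator of the subspace in question consists of the sections of $\VV(d)$ vanishing on $P^\circ$. These are the sections of its torsion subsheaf. \qed

\begin{exas}
(a) Let $X=\PP^2$ and $L=\Oc(1)$. All members of $|L|$ are lines, so $\VV$ is a line bundle. Evaluation at the trivial bundle trivializes it. Hence $H^0(\Mc^d,\mu)\simeq S^dW$ for every $G$ and $d\gg0$.

(b) Let $X=C\times\PP^1$, with $C$ smooth of genus $g$, and let $L$ be the pullback of $\Oc_{\PP^1}(1)$. Then $\VV$ is constant, and $\dim H^0(\Mc^d,\mu)=(d+1)N_g(G)$ for $d\gg0$.
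\end{exas}

\paragraph{C. Semistable sheaves.} Let $G=SL_r$. Then
\[
\Theta=\det R\Gamma(C,Q)^{-1}\otimes\det R\Gamma(C,\Oc_C)^{\otimes r},
\]
and hence
\[
\mu\simeq\det R\Gamma(X,E\otimes L^{-1})\otimes\det R\Gamma(X,E)^{-1}.
\]
The last formula defines $\mu$ on the stack $\mathfrak M^d_H$ of Gieseker $H$-semistable sheaves of rank $r$ with trivialized determinant and $c_2=d$. Whenever $\mu$ descends to the moduli space, its sections there are the same as on the stack.

\begin{cor}\label{cor:gieseker}
For every polarized surface $(X,H)$, every $r\geq2$ and all $d\gg0$,
\[
H^0(\mathfrak M^d_H,\mu)^*\simeq H^0(|L|,\VV(d)).
\]
The dimension of this space is a polynomial in $d$ with leading term $r^gd^n/n!$.
\end{cor}

\prf We first check that all our arguments remain valid if slope stability is added to the definition of a regular bundle. Only the openness in Proposition \ref{prop:glue} and Corollary \ref{cor:twist} need attention.

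A slope stable bundle has stable restriction to a general curve in $|NH|$ for suitable large $N$ \cite[Th.~7.2.8]{HL}. Take such a curve missing the points $x_i$. Stability on this curve is an open condition on $\Bc_m$, and it implies slope stability of $E$. This gives the openness.

In Proposition \ref{prop:twist}, include all the $\bigwedge^p\CC^r$ in $R$ and take $c\leq0$. Suppose $E_{te}$ has a subsheaf of rank $p$, with $0<p<r$, and of degree $\geq0$. Its determinant maps to $\bigwedge^pE$ with decomposable image. So $E$ also has such a subsheaf. Thus twisting preserves stability. Stable regular bundles are obtained by twisting any stable bundle.

For $d\gg0$, the stack $\mathfrak M^d_H$ is nonempty, normal and irreducible, and slope stable bundles are dense in it \cite{GL,OG}, \cite[Ths.~9.3.3, 9.4.3]{HL}. So it contains the terms $\Mc^d$ of a tower of stable regular bundles as dense open substacks. It remains to extend every section of $\mu$ from $\Mc^d$ to $\mathfrak M^d_H$.

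A section of $\VV(d)$ is determined by its restrictions to local Artinian subschemes $S\subset P$. By Theorem \ref{thm:main}, $H^0(\Mc^d,\mu)$ is therefore spanned by the components of the sections $\res^*(\theta|_S)$. If $S$ is supported at the curve $C$, such a section is defined for all sheaves which are locally free along $C$.

The sheaves which are not locally free form a proper closed substack. Within it, those which are locally free along $C$ are dense. Indeed, the scheme of quotients of $E^{\vee\vee}$ of a given finite length is irreducible \cite[Th.~6.A.1]{HL}, so the singularities of $E$ can be moved off $C$. Hence our section is defined outside codimension $2$, and it extends by normality. \qed

\end{document}
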